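\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Soliton resolution and a Liouville theorem in $L^2$]{Soliton resolution and a Liouville theorem in $L^2$ for the Chern--Simons--Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution, continuously in time, for every $L^2$ solution of the equivariant self-dual Chern--Simons--Schr\"odinger equation. The mass and the equivariance index are arbitrary, and the data need not have finite energy or lie in a weighted space. As a consequence, Dodson's Liouville theorem holds for $L^2$ data and under a weaker localization hypothesis. The main tool is a scale-invariant Morawetz estimate, controlled by the mass alone, for the distance to the solitons.
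\end{abstract}
\maketitle

\section{Introduction}
Fix $m\in\mathbb Z$. For fields of the form $u(t,r)e^{im\theta}$ in the Coulomb gauge, the self-dual Chern--Simons--Schr\"odinger system of Jackiw and Pi \cite{JP} reduces to
\begin{equation}\label{css}
iu_t+u_{rr}+\frac1ru_r-\Big(\frac{m+A_\theta[u]}{r}\Big)^2u-A_t[u]u+|u|^2u=0,
\end{equation}
\[
A_\theta[u]=-\frac12\int_0^r|u|^2s\,ds,\qquad A_t[u]=-\int_r^\infty(m+A_\theta[u])|u|^2\frac{ds}{s}.
\]
We write $L^2=L^2(r\,dr)$, $\Delta_m=\partial_r^2+r^{-1}\partial_r-m^2r^{-2}$, $\|u\|_{\dot H^1_m}=\|u_r\|_{L^2}+\|mu/r\|_{L^2}$ and $H^1_m=L^2\cap\dot H^1_m$. The flow preserves
\[
M[u]=\int_0^\infty|u|^2r\,dr,\qquad E[u]=\frac12\int_0^\infty\Big|u_r-\frac{m+A_\theta[u]}{r}u\Big|^2r\,dr,
\]
and \eqref{css} is the equation $iu_t=\nabla E[u]$. Its symmetries include phase rotation, time reversal, the mass-preserving scaling $\lambda^{-1}u(t/\lambda^2,r/\lambda)$, and the pseudoconformal transform
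\begin{equation}\label{pc}
[\mathcal Cu](t,r)=\frac1{|t|}u\Big(-\frac1t,\frac r{|t|}\Big)e^{ir^2/4t}.
\end{equation}

\begin{definition}[Solitons]
For $m\ge0$, let $\cQ$ be the set of static, zero energy solutions
\[
Q_{\lambda,\gamma}(r)=\frac{e^{i\gamma}}\lambda Q\Big(\frac r\lambda\Big),\qquad Q(r)=\sqrt8(m+1)\frac{r^m}{1+r^{2m+2}},\qquad\lambda>0,\ \gamma\in\R.
\]
For $m<0$, let $\cQ=\emptyset$. In both cases put $\cQ_0=\cQ\cup\{0\}$.
\end{definition}

We use the standard local theory, for which see \cite{LS} and \cite{KK}. Each $u_0\in L^2$ generates a unique solution in $C_tL^2\cap L^4_{t,\mathrm{loc}}L^4$ on a maximal interval $I=(T_-,T_+)$, and $u(t)$ has no strong limit at a finite endpoint. The solution depends continuously on $u_0$, and $H^1_m$ regularity persists. Thus on a compact subinterval of $I$, $u$ is a limit in $C_tL^2$ of $H^1_m$ solutions. We say that $u$ \emph{scatters forward} if $T_+=\infty$ and $e^{-it\Delta_m}u(t)$ converges in $L^2$ as $t\to\infty$. This holds if $T_+=\infty$ and the $L^4_{t,x}$ norm is finite near $t=\infty$.

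Up to the mass of the soliton, the following is known.

\begin{theorem}\label{tLL}
Let $m\ge0$. If $M[u]<M[Q]$, then $u$ scatters in both time directions. If $u_0\in H^1_m$, $M[u]=M[Q]$, $T_+=\infty$, and $u$ does not scatter forward, then $u_0\in\cQ$.
\end{theorem}
\begin{proof}
See Liu--Smith \cite{LS} for the first statement and Li--Liu \cite{LL} for the second.
\end{proof}

For arbitrary mass, Dodson obtained a Liouville theorem in the energy space.

\begin{theorem}\label{tD}
Let $m\ge1$ and $0\ne u_0\in H^1_m$. If $I$ is unbounded and
\begin{equation}\label{tight}
\lim_{R\to\infty}\sup_{t\in I}\|u(t)\|_{L^2(r\ge R)}=0,
\end{equation}
then $u_0\in\cQ$.
\end{theorem}
\begin{proof}
See \cite{D1}.
\end{proof}

Kim, Kwon and Oh \cite{KKO} proved soliton resolution for finite time blowup solutions with $u_0\in H^1_m$, and for global solutions with $u_0\in H^1_m$ and $ru_0\in L^2$. They posed as an open problem the resolution of global $H^1_m$ solutions and, beyond that, of $L^2$ solutions. For $L^2$ data, Dodson \cite{D2} showed that if $m\ge1$ and $M[u]<2M[Q]$, then a non-scattering solution converges weakly to $Q$, up to symmetries, along one sequence of times. Our main result solves the problem in $L^2$.

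\begin{theorem}[Soliton resolution]\label{tres}
Let $m\in\mathbb Z$ and $u_0\in L^2$, and suppose that $u$ does not scatter forward. Then $m\ge0$, and there are $u_+\in L^2$ with $M[u_+]=M[u]-M[Q]$ and continuous functions $\lambda(t)>0$, $\gamma(t)\in\R$ such that, as $t\to T_+$,
\begin{align*}
&\|u(t)-Q_{\lambda(t),\gamma(t)}-u_+\|_{L^2}\to0,&&\lambda(t)=o\big(\sqrt{T_+-t}\big),&&\text{if }T_+<\infty,\\
&\|u(t)-Q_{\lambda(t),\gamma(t)}-e^{it\Delta_m}u_+\|_{L^2}\to0,&&\lambda(t)=o(\sqrt t),&&\text{if }T_+=\infty.
\end{align*}
\end{theorem}

The new case is $m\ge0$. For $m<0$ the theorem says that all solutions scatter, and it is observed in \cite{D2} and \cite{D3} that this follows from the method of \cite{LS}.

\begin{theorem}[Liouville theorem]\label{tliou}
Let $m\in\mathbb Z$ and $0\ne u_0\in L^2$. Suppose that $T_+=\infty$ and
\begin{equation}\label{cone}
\liminf_{t\to\infty}\|u(t)\|_{L^2(r\ge ct)}=0\qquad\text{for every }c>0.
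\end{equation}
Suppose also that either (i) $u$ does not scatter backward, or (ii) $u_0\in H^1_m$. Then $m\ge0$ and $u_0\in\cQ$.
\end{theorem}

\begin{remark}
If $I$ is unbounded and $u\ne0$ satisfies \eqref{tight}, then \eqref{cone} and (i) hold, after reversing time if necessary. Hence Theorem \ref{tD} is true for all $L^2$ data and all $m$. We do not prove that \eqref{cone} alone suffices for $L^2$ data. That would amount to classifying the threshold solutions of infinite energy which scatter in exactly one direction; see \cite{D3}.
\end{remark}

Both theorems rest on one estimate. For $0<R\le\infty$ set
\[
d_R(u)=\inf_{q\in\cQ_0}\|u-q\|_{L^2(r<R)},\qquad\cD(u)=\sup_{0<R<\infty}\frac{d_R(u)^2}R.
\]
Unless indicated otherwise, implicit constants depend only on $m$ and an upper bound for the mass.

\begin{theorem}[Morawetz estimate]\label{tmor}
For every $L^2$ solution and every $[t_0,t_1]\subset I$,
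\begin{equation}\label{mor}
\int_{t_0}^{t_1}\cD(u(t))^2\,dt\lesssim d_\infty(u(t_0))+d_\infty(u(t_1))\lesssim1.
\end{equation}
\end{theorem}

The argument has three steps. In Section 2 we use the fact that away from the origin \eqref{css} behaves like the one dimensional cubic equation, which is mass-subcritical. This produces the radiation, and limits how much mass can concentrate on thin annuli. Estimating outgoing waves from the future and incoming waves from the past is an idea we take from Killip--Tao--Visan \cite{KTV}. Tao \cite{T2} used it to prove exterior Strichartz bounds depending only on the mass for the radial mass-critical NLS, and Lemma \ref{lstr} is an analogue of his result. See \cite{KwK} and \cite{MD} for recent work on the radiation of that equation at a blowup time.

In Section 3 we prove Theorem \ref{tmor}. We replace the dilation generator in the virial identity by a bounded function of it. Observables of this type were used by Soffer and by Liu--Soffer, see \cite{So} and \cite{LSo}; compare also the frequency localized Morawetz estimates of \cite{TVZ}. We add a correction which makes the resulting errors quadratic in the distance to the solitons. The errors are not small, but they can be removed by Gronwall's inequality in the truncation parameter. This step relies on the coercivity of the energy proved in \cite{KKO}.

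In Sections 4 and 5 we deduce Theorems \ref{tres} and \ref{tliou}. As in \cite{KKO}, global solutions are treated by means of \eqref{pc}.

\section{Estimates away from the origin}
Let $\psi=r^{1/2}u$ for $r>0$ and $\psi=0$ for $r\le0$. Norms of $\psi$ are taken with respect to $dr$ on $\R$. For $r>0$,
\begin{equation}\label{1d}
i\psi_t+\psi_{rr}=F:=\Big(\frac{(m+A_\theta)^2-\frac14}{r^2}+A_t-\frac{|\psi|^2}r\Big)\psi.
\end{equation}
Since $|A_\theta|\lesssim1$ and $|A_t|\lesssim r^{-2}$,
\begin{equation}\label{F}
\|F(t)\|_{L^1(r\ge R)}\lesssim R^{-3/2}+R^{-1}\|\psi(t)\|_{L^\infty(r\ge R)}.
\end{equation}

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. Let $P^\pm_\nu$ be the Fourier multiplier on $\R$ with symbol $\chi(\pm\xi/4\nu)$, let $P^0_\nu=1-P^+_\nu-P^-_\nu$, and let $U(t)=e^{it\partial_r^2}$. The Strichartz estimate gives $U(t):L^2\to L^4_tL^\infty_r$. By van der Corput's lemma the kernel of $U(t)P_\nu^\pm$ is $O(|t|^{-1/2})$, so the associated Duhamel operators map $L^{4/3}_tL^1_r$ to $L^4_tL^\infty_r$.

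If $N\ge1$, $\tau\ge0$, $\rho=1+N\tau$, and $g$ is supported in $[1,\infty)$, then
\begin{equation}\label{out}
\|U(\tau)P^+_Ng\|_{H^1(r<\rho/2)}\lesssim N^{-3}\rho^{-3}\min(\|g\|_{L^1},\|g\|_{L^2}).
\end{equation}
Indeed, let $r\le\rho/2$, $r'\ge1$ and $\ell=N\tau+r'-r\ge\rho/2$. On $\xi\ge N$ the phase $(r-r')\xi-\tau\xi^2$ has derivative at least $\tau\xi+\ell$ in absolute value, so each integration by parts gains $(\xi\ell)^{-1}$. The kernel and its $r$ derivative are therefore $O(N^{-3}\ell^{-5})$, which gives \eqref{out}. By conjugation, \eqref{out} also holds for $U(-\tau)P^-_N$.

\begin{lemma}\label{lstr}
If $J\subset I$ is an interval and $|J|\le R^2$, then
\[
\|\psi\|_{L^4_tL^\infty_r(J\times[R/4,\infty))}\lesssim1,\qquad\|F\|_{L^{4/3}_tL^1_r(J\times[R/4,\infty))}\lesssim|J|^{1/2}R^{-1}.
\]
\end{lemma}
\begin{proof}
The second bound follows from the first and \eqref{F}. For the first, by approximation we may work with an $H^1_m$ solution on a compact interval $I_0$. Then $\psi$ is bounded, by the radial Sobolev inequality. For $0<\delta\le1$, let $\Theta<\infty$ be the supremum of $\|\psi\|_{L^4_tL^\infty_r(J\times[R,\infty))}$ over all $R>0$ and $J\subset I_0$ with $|J|\le\delta R^2$. Take such a pair, rescale to $R=1$, and write $J=[t_0,t_1]$. We have
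\begin{equation}\label{cut}
(i\partial_t+\partial_r^2)(\chi\psi)=\chi F+G,\qquad G=2(\chi'\psi)_r-\chi''\psi,
\end{equation}
and so
\[
P_1^+\chi\psi(t)=U(t-t_1)P_1^+\chi\psi(t_1)+i\int_t^{t_1}U(t-s)P_1^+(\chi F+G)(s)\,ds.
\]
Since $\chi'$ is supported in $[\frac14,\frac12]$, duality and \eqref{out} show that $G$ contributes $O(1)$ in $L^\infty(r\ge1)$. We treat $P_1^-\chi\psi$ in the same way, starting from $t_0$, and $P_1^0\chi\psi$ by Bernstein's inequality. By Strichartz and \eqref{F},
\[
\|\psi\|_{L^4_tL^\infty_r(J\times[1,\infty))}\lesssim1+\delta^{1/2}\|\psi\|_{L^4_tL^\infty_r(J\times[1/4,\infty))}\lesssim1+\delta^{1/2}\Theta,
\]
where $J$ was cut into $16$ pieces in the last step. Thus $\Theta\lesssim1$ for a small fixed $\delta$. Subdividing a general $J$ finishes the proof.
\end{proof}

Next, outgoing waves are almost free in the whole future, and incoming waves in the whole past.

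\begin{lemma}\label{ltrans}
If $N\ge1$, $R>0$, and $s,t\in I$ satisfy $\pm(s-t)\ge0$, then
\[
\big\|P^\pm_{N/R}\big(\psi(t)-U(t-s)\psi(s)\big)\big\|_{L^2(r\ge R)}\lesssim N^{-1/2}.
\]
\end{lemma}
\begin{proof}
By symmetry take the sign $+$, $R=1$ and $t=0$. Let $g\in C_c^\infty(1,\infty)$ with $\|g\|_{L^2}=1$, and put $\varphi(\tau)=U(\tau)P_N^+g$. We must show that $\int\psi\bar\varphi\,dr$ changes by $O(N^{-1/2})$ on $[0,s]$. Let $\rho=1+N\tau$ and $\theta=\chi(r/\rho)$. By \eqref{out},
\[
\|(1-\theta)\varphi\|_{L^\infty_\tau L^2_r}+\|(i\partial_\tau+\partial_r^2)(\theta\varphi)\|_{L^1_\tau L^2_r}\lesssim N^{-3}.
\]
By \eqref{1d}, the change is therefore $O(N^{-3}+\|\theta F\|_{L^{4/3}_\tau L^1_r}\|\varphi\|_{L^4_\tau L^\infty_r})$. The times with $2^j\le\rho<2^{j+1}$ form an interval of length at most $2^j/N$, on which $\theta$ is supported in $r\ge2^j/4$. So Lemma \ref{lstr} gives $\|\theta F\|_{L^{4/3}_\tau L^1_r}\lesssim\sum_{j\ge0}(2^jN)^{-1/2}\lesssim N^{-1/2}$.
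\end{proof}

\begin{proposition}[Radiation]\label{prad}
Let $u$ be a solution on $[-1,0)$. Then $u(t)$ converges weakly to some $z\in L^2$ as $t\to0$, and for $N\ge1$,
\[
\limsup_{t\to0}\|u(t)-z\|_{L^2(r\ge N|t|^{1/2})}\lesssim N^{-1/2}.
\]
\end{proposition}
\begin{proof}
For $\phi\in C_c^\infty(0,\infty)$, the derivative of $\int\psi\bar\phi$ is integrable on $[-1,0)$ by Lemma \ref{lstr}. Hence $\psi(t)$ has a weak limit $\psi_*=r^{1/2}z$. Fix $N$, and let $R=N|t|^{1/2}$ and $\nu=N/R=|t|^{-1/2}$. Apply Lemma \ref{ltrans} with $s=-1$ and with $s\to0$. This gives
\[
\sum_\pm\|P_\nu^\pm\psi(t)\|_{L^2(r\ge R)}\lesssim\|P_\nu^-\psi(-1)\|_{L^2}+\|P^+_\nu\psi_*\|_{L^2}+N^{-1/2}=o(1)+N^{-1/2}.
\]
Let $\chi_R=\chi(\cdot/R)$. The decay of the kernel of $P^0_\nu$ gives $\|P_\nu^0(1-\chi_R)\psi(t)\|_{L^2(r\ge R)}\lesssim N^{-1}$. Now use \eqref{cut} on $[t,0)$, with $\chi_R$ in place of $\chi$. Since $\|P^0_\nu G\|_{L^2}\lesssim NR^{-2}$, the dual Strichartz estimate and Lemma \ref{lstr} yield
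\[
\|P^0_\nu(\chi_R\psi(t)-U(t)\chi_R\psi_*)\|_{L^2}\lesssim|t|^{1/2}R^{-1}+|t|NR^{-2}\lesssim N^{-1}.
\]
Finally, $P^0_\nu U(t)\chi_R\psi_*\to\psi_*$ in $L^2$ as $t\to0$.
\end{proof}

We now change to the variable $x=\log r$ and set
\begin{equation}\label{v}
v(t,x)=e^xu(t,e^x),\qquad\|v(t)\|_{L^2(\R)}=\|u(t)\|_{L^2}.
\end{equation}
Let $\Delta_L$, $L=1,2,4,\dots$, be inhomogeneous Littlewood--Paley projections in $x$. Bernstein's inequality bounds $\sum_LL^{-1}\|\Delta_Lv(t)\|_{L^\infty}^2$ at each time. The next result says that the supremum in time may be placed inside the sum.

\begin{proposition}\label{penv}
Let $[t_0,t_1]\subset I$ and $\beta_L=\sup_{t\in[t_0,t_1]}\|\Delta_Lv(t)\|_{L^\infty}$. Then $\sum_LL^{-1}\beta_L^2\lesssim1$.
\end{proposition}
\begin{proof}
We may restrict to $L\ge8$. Split $\Delta_L=\Delta_L^++\Delta_L^-$ according to the sign of the frequency. We treat $\Delta_L^+$; for $\Delta_L^-$ replace $t_1$ by $t_0$ below. Choose arbitrary $s_L\in[t_0,t_1]$ and $r_L>0$. For a fixed $\phi$ with $\hat\phi$ smooth and supported in $[\frac12,2]$,
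\[
c_L:=L^{-1/2}\Delta_L^+v(s_L,\log r_L)=\int_0^\infty\psi(s_L,r)\,(L/r)^{1/2}\,\overline{\phi(L\log(r/r_L))}\,dr.
\]
Let $\xi_L=L/r_L$ and $\varphi_L(r)=\xi_L^{1/2}\phi(\xi_L(r-r_L))$. Replacing $(L/r)^{1/2}\phi(L\log(r/r_L))$ by $\varphi_L$ makes an error $O(L^{-1})$ in $L^2$. This follows from Taylor's theorem where $|r-r_L|\le r_L/2$, and from the decay of $\phi$ elsewhere. Moreover $P^+_{\xi_L/4}\varphi_L=\varphi_L$ and $\|\varphi_L\|_{L^2(r\le r_L/2)}\lesssim L^{-1}$. So Lemma \ref{ltrans}, with $R=r_L/2$ and $N=L/8$, gives
\[
c_L=\int\psi(t_1)\,\overline{e_L}\,dr+O(L^{-1/2}),\qquad e_L=U(t_1-s_L)\varphi_L.
\]

Let $L'\ge8L$. By Plancherel, $\int e_L\overline{e_{L'}}=0$ unless $\frac14\le\xi_L/\xi_{L'}\le4$. In that case
\[
\int e_L\overline{e_{L'}}\,dr=\int_{1/2}^2e^{i(\alpha\eta+\beta\eta^2)}A(\eta)\,d\eta,\qquad\alpha=\xi_L(r_{L'}-r_L)\ge\frac{L'}4-L\ge\frac{L'}8,
\]
with $\beta\in\R$ and $A$ bounded in $C^1$. The first derivative test if $|\beta|\le\alpha/8$, and the second derivative test otherwise, bound this by $O(L'^{-1/2})$. By Schur's test the Gram matrix of $(e_L)$ is bounded on $\ell^2$. Hence $\sum|c_L|^2\lesssim1$, uniformly in the choice of $s_L$ and $r_L$.
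\end{proof}

\section{A Morawetz estimate modulo solitons}
Here we prove Theorem \ref{tmor}. Each $d_R$ is Lipschitz on $L^2$, so $\cD$ is lower semicontinuous. By approximation and Fatou's lemma, we may assume that $u$ is an $H^1_m$ solution.

We identify functions of $r$ with functions of $x$ through \eqref{v}. Primes and $\partial$ denote $x$ derivatives, $\int^x$ means $\int_{-\infty}^x$, and $\|\cdot\|_2$, $\|\cdot\|_\infty$ refer to $dx$. The solitons become $e^{i\gamma}\mathsf Q(x-\log\lambda)$, where
\[
\mathsf Q(x)=\sqrt2(m+1)\operatorname{sech}((m+1)x).
\]
Let $d\mu=e^{-2x}dx$, $\langle f,g\rangle_\mu=\re\int\bar fg\,d\mu$ and $\|f\|_\mu=\|f\|_{L^2(\mu)}$. The space $H^1_m$ becomes the space $\cH$ with norm $\|f\|_2+\|f'-f\|_\mu+\|mf\|_\mu$. The energy becomes $\frac12\|p(f)\|_\mu^2$, where
\[
p(f)=f'-(1+a_f)f,\qquad a_f=m-\frac12\int^x|f|^2.
\]
The differential of $p$ at $f$ is
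\[
\cL_fh=h'-(1+a_f)h+f\int^x\re(\bar fh).
\]
For $q\in\cQ_0$ we have $p(q)=0$, and hence $\cL_qq'=0$ by translation invariance.

\subsection{Coercivity}
We take the following fact from \cite{KKO}.

\begin{proposition}\label{pKKO}
Let $w\in H^1_m$ have bounded mass. Then either $\|w\|_{\dot H^1_m}\lesssim E[w]^{1/2}$, or $m\ge0$ and, for some $\lambda$ and $\gamma$,
\[
\|w-Q_{\lambda,\gamma}\|_{\dot H^1_m}+\|r^{-1}(w-Q_{\lambda,\gamma})\|_{L^2(r\ge\lambda)}\lesssim E[w]^{1/2}.
\]
\end{proposition}
\begin{proof}
See \cite[Section 3]{KKO} for $m<0$ and \cite[Proposition 4.1]{KKO} for $m\ge0$. The adapted norm $\dot{\mathcal H}^1_m$ used there controls the left side after rescaling.
\end{proof}

Because Hardy's inequality fails when $m=0$, we need a weight. By $\omega$ we always mean
\[
\omega\equiv1\quad\text{if }m\ne0,\qquad\omega(x)=\min(1,e^{(x-x_0)/2})\text{ for some }x_0\in\R\quad\text{if }m=0.
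\]
Let $\cM h(x)=\int e^{-2|x-y|}|h(y)|\,dy$. By Young's inequality, $\cM$ and $\int^x$ are bounded on $L^2(\mu)$, and $\cM$ is bounded on $L^2(\omega^2\mu)$. Also $\cM\omega\lesssim\omega$ and $\|\cM h\|_\infty+\|\cM h\|_2\lesssim\|h\|_2$.

\begin{lemma}\label{lcoer}
Let $f\in\cH$ and $\kappa>0$ satisfy $\|f\|_2\lesssim1$ and $\|p(f)\|_\mu\lesssim\kappa$. Then there are $q\in\cQ_0$ and a weight $\omega$ such that $\epsilon=f-q$ satisfies
\begin{gather}
\|\epsilon'-\epsilon\|_\mu+\|\omega\epsilon\|_\mu+\|\omega\epsilon'\|_\mu\lesssim\kappa,\label{c1}\\
|q|+|q'|+|a_q|+\|q\|_{L^2(-\infty,x)}\lesssim\omega,\qquad|f|\lesssim(1+\|f\|_\infty)\,\omega,\label{c2}\\
\|\epsilon\|_{L^2(x<\log R)}^2\lesssim R\kappa\qquad\text{for all }R>0.\label{c3}
\end{gather}
\end{lemma}
\begin{proof}
For $m\ne0$, \eqref{c1} and \eqref{c2} follow directly from Proposition \ref{pKKO}. Let $m=0$. If the second alternative holds with $\lambda\kappa\le1$, take $q=Q_{\lambda,\gamma}$ and $e^{x_0}=\lambda$. Otherwise $\|f'-f\|_\mu\lesssim\kappa$, since $\|Q_{\lambda,\gamma}\|_{\dot H^1_0}\sim\lambda^{-1}$, and we take $q=0$ and $e^{x_0}=1/\kappa$. In both cases $\eta=e^{-x}\epsilon$ satisfies
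\[
\|\eta'\|_2+\|\eta\|_{L^2(x>x_0)}\lesssim\kappa\le e^{-x_0},
\]
where in the second case we used $\|f\|_2\lesssim1$. Hence $|\eta(x)|\lesssim\kappa(1+x_0-x)^{1/2}$ for $x\le x_0$, and \eqref{c1} and \eqref{c2} follow.

For every $m$, we have $e^x/\omega\le R+(R/\kappa)^{1/2}$ when $x<\log R$. So \eqref{c1} gives \eqref{c3} if $R\kappa\le1$. If $R\kappa>1$, use $\|\epsilon\|_2\lesssim1$.
\end{proof}

\subsection{A truncated virial identity}
For real $N\ge4$ define
\[
K_\pm=N(N\pm\partial)^{-1},\qquad T=T_N=\frac N2(K_--K_+)=\partial K_+K_-.
\]
Thus $K_\pm f(x)=N\int_0^\infty e^{-Ny}f(x\mp y)\,dy$. Uniformly in $N$ and $x_0$, the $K_\pm$ are bounded on $L^2(dx)$, $L^\infty$, $L^{3/2}(\mu)$, $L^2(\mu)$ and $L^2(\omega^2\mu)$, and $K_\pm\omega\lesssim\omega$. The operator $T$ is real and antisymmetric, with symbol $iN^2\xi/(N^2+\xi^2)$. We have
\begin{equation}\label{K}
\partial K_\pm=\pm N(1-K_\pm),\qquad[K_\pm,a]=\mp N^{-1}K_\pm a'K_\pm.
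\end{equation}
The first identity shows that $b_f:=\frac12\re(\overline{K_+f}\,K_-f)$ equals $\int^x\re(\bar fTf)$. The second shows that $[T,a]=\frac12\sum_\pm K_\pm a'K_\pm$. Therefore
\begin{equation}\label{E}
\cL_fTf=Tp(f)+\cE(f),\qquad\cE(f)=-\frac14\sum_\pm K_\pm(|f|^2K_\pm f)+b_ff.
\end{equation}
The error $\cE$ need not vanish on solitons. The next lemma repairs this.

\begin{lemma}\label{lcor}
There is a $C^1$ functional $C_N$ on $L^2(\R)$, vanishing on $\cQ_0$, such that $dC_N[f]h=\im\int\bar hX(f)\,dx$, where
\[
X(q)=q'-Tq\qquad\text{for }q\in\cQ_0.
\]
Moreover $X=X_1+X_2$, where $X_1$ is a convolution operator, and for $\|f\|_2+\|g\|_2\lesssim1$ and $0\le k\le2$,
\begin{align}
|\partial^k(X_j(f)-X_j(g))|&\lesssim N^{-2}\cM(f-g),&&j=1,2,\label{X1}\\
|\partial^k(X_2(f)-X_2(g))|&\lesssim N^{-2}B\omega\,\cM(f-g)&&\text{if }\cM f+\cM g\le B\omega.\label{X2}
\end{align}
\end{lemma}
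\begin{proof}
For $m<0$ take $C_N=0$. For $m\ge0$, we first construct a smoothing map that fixes every soliton. Choose $0<\delta<1$ with $\mathsf Q''<0$ on $[-2\delta,2\delta]$. Choose an even $\varphi\in C_c^\infty(-\delta,\delta)$ with $\varphi\ge0$ and $\int\varphi=1$. Then $\Phi=\varphi*\mathsf Q$ is positive, even and real analytic, with $\Phi''<0$ on $[0,\delta]$ and $\Phi'<0$ on $(0,\infty)$. So $\mathsf Q/\Phi=\vartheta(\Phi^2)$ for a smooth $\vartheta$ on $(0,\Phi(0)^2)$.

Near $x=0$, both $\mathsf Q/\Phi$ and $\Phi^2$ are analytic functions of $x^2$. Near $x=\infty$, both are analytic functions of $e^{-2(m+1)x}$. In each case $\Phi^2$ has nonzero derivative at zero in the new variable. Hence $\vartheta$ extends to a real function in $C_c^\infty(\R)$. Put
\[
\Psi(z)=\vartheta(|z|^2)z,\qquad\Pi f=\Psi(\varphi*f).
\]
The map $\Pi$ is smooth from $L^2$ to each $H^k$, and it commutes with translations and phase rotations. Thus $\Pi q=q$ on $\cQ_0$.

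Let $S=\partial-T=-N^{-2}\partial^3K_+K_-$ and
\[
C_N(f)=\im\int\bar f\,S\Pi f\,dx-\frac12\im\int\overline{\Pi f}\,S\Pi f\,dx.
\]
This vanishes on $\cQ_0$ because $\mathsf Q$ and $S$ are real. Since $S$ is antisymmetric, differentiation gives
\[
X(f)=S\Pi f+\varphi*\big\{\Psi_z(\varphi*f)H-\Psi_{\bar z}(\varphi*f)\bar H\big\},\qquad H=S(f-\Pi f).
\]
In particular $X(q)=Sq$ on $\cQ_0$. Let $X_1$ be the operator obtained on replacing $\Psi(z)$ by $\vartheta(0)z$, and let $X_2=X-X_1$.

Integrate by parts the three derivatives in $H$. Then $N^2\partial^kX(f)$ is a linear combination of $K_+K_-\partial^{k+3}\Pi f$ and of terms
\[
\varphi^{(j)}*\big\{\partial^l[\Psi_*(\varphi*f)]\,K_+K_-(f-\Pi f)\big\},
\]
where $\Psi_*$ is $\Psi_z$ or $\Psi_{\bar z}$ and the last factor may be conjugated. Write $[h](x)=\int_{x-1}^{x+1}|h|$. Each derivative of $\varphi*f$ is $O([f])=O(1)$. So $\partial^l\Pi f$ and $\partial^l[\Psi_*(\varphi*f)]$ are bounded, and they change pointwise by $O([f-g])$ when $f$ is replaced by $g$. Since $K_+K_-$ has kernel $\frac N2e^{-N|x|}$,
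\[
[K_+K_-h](x)+K_+K_-[h](x)\lesssim\int e^{-4|x-y|}|h(y)|\,dy.
\]
These facts give \eqref{X1}. Once the linear part is removed, each term of the difference has one more factor bounded by $(\cM f+\cM g)(y)$, where $y$ is $x$ or an integration variable. Since $\omega(y)\le e^{|x-y|/2}\omega(x)$, this gives \eqref{X2}.
\end{proof}

The map $T+X$ is continuous on $\cH$. For $T$ and $X_1$ this holds because they are convolutions. For $X_2$ it follows from \eqref{X1}, together with \eqref{X2} when $m=0$; in that case take $x_0=0$, so that $\cM f\lesssim\|f\|_\cH\,\omega$ and $\|\omega f\|_\mu\lesssim\|f\|_\cH$. Since $u\in C_tH^1_m\cap C^1_tH^{-1}_m$, we may differentiate
\[
V_N(v)=\frac12\im\int\bar v\,T_Nv\,dx+C_N(v)
\]
in time. From now on $p=p(v)$. By $iu_t=\nabla E[u]$ and \eqref{E},
\begin{equation}\label{vir}
\frac d{dt}V_N(v)=\langle p,\cL_v(Tv+X(v))\rangle_\mu=\langle p,Tp\rangle_\mu+\langle p,\cG(v)\rangle_\mu,
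\end{equation}
where $\cG(f)=\cE(f)+\cL_fX(f)$. For $q\in\cQ_0$ we have $\cG(q)=\cL_qq'-Tp(q)=0$.

\subsection{The error term}
With $\beta_L$ as in Proposition \ref{penv}, define a frequency envelope in the sense of \cite{T1} by
\[
B_N=1+\sum_L\min(1,(N/L)^{3/4})\beta_L.
\]
Since $\|K_\pm\Delta_Lv\|_\infty\lesssim\min(1,N/L)\beta_L$, Proposition \ref{penv} and Young's inequality give, on $[t_0,t_1]$,
\begin{equation}\label{B}
\|K_\pm v\|_\infty\lesssim B_N,\qquad B_N\le B_{2N}\le2^{3/4}B_N,\qquad\int_4^\infty B_N^2\frac{dN}{N^2}\lesssim1.
\end{equation}
Decompose $v=f_N+\zeta_N$, where
\[
\zeta_N=(N+\partial)^{-1}p,\qquad f_N=K_+v+N^{-1}K_+((1+a_v)v).
\]
Both pieces lie in $\cH$. Dropping the index $N$, we have $f'=(1+a_v)v+N\zeta$, and so
\begin{equation}\label{f}
\|f\|_2\lesssim1,\qquad|f|\lesssim B,\qquad|v|\lesssim B+|\zeta|,\qquad|f'|\lesssim B+N|\zeta|.
\end{equation}
Also $p(f)=(N+1+a_v)\zeta+(a_v-a_f)f$. By Cauchy--Schwarz,
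\begin{equation}\label{pf}
|a_v-a_f|\lesssim e^x\|\zeta\|_\mu,\qquad\text{and hence}\qquad\|p(f)\|_\mu\lesssim N\|\zeta\|_\mu.
\end{equation}

\begin{lemma}\label{lerr}
Let $y_N=N^{1/2}\|\zeta_N\|_\mu$. At each time in $[t_0,t_1]$,
\[
|\langle p,\cG(v)\rangle_\mu|\lesssim B_N^2\Big(\sum_{k\ge0}2^{-k/8}y_{2^kN}\Big)^2.
\]
\end{lemma}
\begin{proof}
We may assume $\kappa:=N\|\zeta\|_\mu>0$, since otherwise $p=0$. The main task is to show that
\begin{equation}\label{goal}
|\langle p,\cG(v)\rangle_\mu|\lesssim NB^2\|\zeta\|_\mu^2+NB\|\zeta\|_{L^3(\mu)}^3.
\end{equation}
Call $G$ \emph{acceptable} if $N|G|+|G'|\le G_1+G_2$, where
\[
\|G_1\|_\mu\lesssim B^2\kappa,\qquad\|G_2\|_{L^{3/2}(\mu)}\lesssim NB\|\zeta\|^2_{L^3(\mu)}.
\]
Since $\langle p,G\rangle_\mu=\langle\zeta,(N+2)G-G'\rangle_\mu$, an acceptable term obeys the bound \eqref{goal}.\medskip

\noindent\emph{Step 1: the difference $\cG(v)-\cG(f)$.} Write
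\[
\cG(g)=-\frac14\sum_\pm K_\pm(|g|^2K_\pm g)+c_gg+(\partial-1-a_g)X(g),\qquad c_g=b_g+\int^x\re(\bar gX(g)).
\]
Let $Z_0=|\zeta|+K_+|\zeta|+K_-|\zeta|+\cM\zeta$ and $Z=Z_0+\int^xZ_0$, so that $\|Z\|_\mu\lesssim\|\zeta\|_\mu$. We take the three terms in turn.

By \eqref{B} and \eqref{f}, the function $H=|v|^2K_\pm v-|f|^2K_\pm f$ satisfies $|H|\lesssim B^2Z+B|\zeta|^2$. By \eqref{K}, $|(K_\pm H)'|\le N(|H|+K_\pm|H|)$. So $K_\pm H$ is acceptable.

Next, $c_vv-c_ff=c_v\zeta+(c_v-c_f)f$. Recall that $c_g'=\re(\bar g(Tg+X(g)))$, and note that $|Tv|\lesssim NB$ and $|T\zeta|\le NZ$. Together with the formula for $b_g$ and \eqref{X1}, this gives
\begin{gather*}
|c_v|+|c_f|\lesssim B^2,\qquad|c_v'|\lesssim NB(B+|\zeta|),\\
|c_v-c_f|\lesssim BZ,\qquad|(c_v-c_f)'|\lesssim NBZ.
\end{gather*}
By \eqref{f}, $G=(c_v-c_f)f$ satisfies $N|G|+|G'|\lesssim NB^2Z$, and is acceptable. The term $c_v\zeta$ is treated directly. Because $c_v$ is real,
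\[
\langle p,c_v\zeta\rangle_\mu=\int\Big((N+1)c_v-\frac12c_v'\Big)|\zeta|^2\,d\mu,
\]
which obeys \eqref{goal}.

The last difference is $(\partial-1-a_f)(X(v)-X(f))-(a_v-a_f)X(v)$. The first summand and its derivative are $O(N^{-2}B^2Z)$. For the second, \eqref{X1} shows that $X(v)$ and $X(v)'$ are $O(N^{-2})$ in $L^2(dx)\cap L^\infty$. It is therefore acceptable, by \eqref{pf} and $|(a_v-a_f)'|\lesssim B|\zeta|+|\zeta|^2$.\medskip

\noindent\emph{Step 2: the term $\cG(f)$.} By \eqref{pf}, Lemma \ref{lcoer} applies to $f$. Take $q$, $\epsilon$ and $\omega$ from that lemma. Then $|f|\lesssim B\omega$ and $\cG(f)=\cG(f)-\cG(q)$.

The expression $\cE(g)$ in \eqref{E} becomes zero if each $K_\pm$ is replaced by the identity, and $K_\pm-1=\mp N^{-1}K_\pm\partial$. Hence $N\cE(g)$ and $\cE(g)'$ are both finite linear combinations of real-trilinear expressions $\Lambda(g',g,g)$, built from products, conjugations and the operators $K_\pm$. Each of these satisfies
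\[
\|\Lambda(g_1,g_2,g_3)\|_\mu\lesssim\|\omega g_i\|_\mu\|g_j/\omega\|_\infty\|g_k\|_\infty,\qquad\{i,j,k\}=\{1,2,3\}.
\]
Now
\[
\Lambda(f',f,f)-\Lambda(q',q,q)=\Lambda(\epsilon',f,f)+\Lambda(q',\epsilon,f)+\Lambda(q',q,\epsilon),
\]
which is $O(B^2\kappa)$ in $L^2(\mu)$ by \eqref{c1} and \eqref{c2}. So $\cE(f)-\cE(q)$ is acceptable.

Put $\Xi=X(f)-X(q)$, $c=\int^x\re(\bar f\,\Xi+\bar\epsilon X(q))$ and $c_0=\int^x\re(\bar qX(q))$. Then
\[
\cL_fX(f)-\cL_qX(q)=(\partial-1)\Xi-a_q\Xi-(a_f-a_q)X(f)+cf+c_0\epsilon.
\]
We claim that each of the five terms, and its derivative, is $O(N^{-2}B^2\kappa)$ in $L^2(\mu)$.
\begin{enumerate}
\item We have $(\partial-1)\Xi=X_1(\epsilon'-\epsilon)+(\partial-1)(X_2(f)-X_2(q))$. Apply \eqref{X1}, \eqref{X2} and \eqref{c1}.
\item Use $|a_q|+|a_q'|\lesssim\omega$, \eqref{X1} and $\|\omega\cM\epsilon\|_\mu\lesssim\kappa$.
\item Since $|(a_f-a_q)'|\lesssim B\omega|\epsilon|$, both $a_f-a_q$ and its derivative are $O(B\kappa)$ in $L^2(\mu)$. Also $|X(f)|+|X(f)'|\lesssim N^{-2}$.
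\item Since $|c'|\lesssim N^{-2}B\omega(|\epsilon|+\cM\epsilon)$, both $c$ and $c'$ are $O(N^{-2}B\kappa)$ in $L^2(\mu)$. Also $\|c\|_\infty\lesssim N^{-2}$ by Cauchy--Schwarz. Now use \eqref{f}.
\item By \eqref{c2}, $|c_0|+|c_0'|\lesssim N^{-2}\omega$. Apply \eqref{c1}.
\end{enumerate}
Thus $\cG(f)$ is acceptable, and \eqref{goal} is proved.\medskip

\noindent\emph{Step 3: the cubic term.} Write $\zeta_N=\sum_{k\ge0}z_k$, where
\[
z_k=\zeta_{2^kN}-\zeta_{2^{k+1}N}=f_{2^{k+1}N}-f_{2^kN}.
\]
By Plancherel, $\|\zeta_L\|_\mu$ decreases to zero as $L$ increases, so $\|z_k\|_\mu\le2(2^kN)^{-1/2}y_{2^kN}$. By \eqref{B} and \eqref{f}, $\|z_k\|_\infty\lesssim2^{3k/4}B_N$. Hence
\[
\|\zeta_N\|^3_{L^3(\mu)}\lesssim\sum_{i\le j\le k}\|z_i\|_\infty\|z_j\|_\mu\|z_k\|_\mu\lesssim B_N\Big(\sum_k2^{3k/8}\|z_k\|_\mu\Big)^2\lesssim\frac{B_N}N\Big(\sum_k2^{-k/8}y_{2^kN}\Big)^2.
\]
Inserting this in \eqref{goal} proves the lemma.
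\end{proof}

\subsection{Proof of Theorem \ref{tmor}}
Let $w$ be the unitary Fourier transform of $e^{-x}p$, so that $\|w\|_2^2=2E[u]$. Conjugation by $e^x$ replaces $\partial$ by $\partial+1$. Therefore
\[
y_N^2=\int\frac{N|w|^2}{(N+1)^2+\xi^2}\,d\xi,
\]
and
\[
N^{-2}\langle p,T_Np\rangle_\mu=\frac12\int\Big(\frac{N-1}{(N-1)^2+\xi^2}-\frac{N+1}{(N+1)^2+\xi^2}\Big)|w|^2d\xi=-\frac d{dN}\int\sigma_N|w|^2d\xi,
\]
where
\[
\sigma_N(\xi)=\frac14\log\frac{(N+1)^2+\xi^2}{(N-1)^2+\xi^2}\sim\frac N{(N+1)^2+\xi^2}.
\]

For $4\le L<L'$, consider the functional $W=\int_L^{L'}N^{-2}V_N\,dN$. The symbol of $\int_L^{L'}N^{-2}T_N\,dN$ is $i\int_L^{L'}\xi(N^2+\xi^2)^{-1}dN$, which is bounded by $\pi/2$. With \eqref{X1}, this shows that $W$ is Lipschitz on bounded subsets of $L^2$, uniformly in $L$ and $L'$. Since $W$ vanishes on $\cQ_0$,
\[
|W(v(t_0))|+|W(v(t_1))|\lesssim d:=d_\infty(u(t_0))+d_\infty(u(t_1)).
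\]
Define
\[
Y(L)=\sup_{N\ge L}\int_{t_0}^{t_1}y_N(t)^2\,dt.
\]
This is finite because $E[u]<\infty$. Integrate \eqref{vir} against $N^{-2}\,dN\,dt$ over $[L,L']\times[t_0,t_1]$, apply Lemma \ref{lerr} and Minkowski's inequality, and let $L'\to\infty$. Since $\sigma_{L'}\lesssim1/L'$, we obtain
\[
\int_{t_0}^{t_1}y_L^2\,dt\lesssim d+\int_L^\infty\frac{B_N^2}{N^2}Y(N)\,dN.
\]
The right side is nonincreasing in $L$, so it also bounds $Y(L)$. Gronwall's inequality and \eqref{B} give
\[
Y(4)\lesssim d\,\exp\Big(C\int_4^\infty\frac{B_N^2}{N^2}\,dN\Big)\lesssim d.
\]

Finally, apply Lemma \ref{lcoer} to $f_4$ with any $\kappa>\|\zeta_4\|_\mu$. Since $\|\zeta_4\|_{L^2(x<\log R)}\lesssim\min(1,R\kappa)$, \eqref{c3} gives $d_R(u)^2\lesssim R\kappa$. Hence $\cD(u(t))\lesssim y_4(t)$, and \eqref{mor} follows.\qed

\section{Soliton resolution}
We turn to Theorem \ref{tres}. The quantity $\int\cD(u)^2dt$ is invariant under scaling. Every sequence in $\cQ_0$ has a subsequence converging weakly to an element of $\cQ_0$. Consequently,
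\begin{equation}\label{weak}
w_n\rightharpoonup w\text{ in }L^2\quad\text{and}\quad\cD(w_n)\to0\qquad\Longrightarrow\qquad w\in\cQ_0.
\end{equation}

\begin{lemma}\label{lstat}
Let $u_n$ be solutions of bounded mass on intervals $J_n$ of bounded length, with $\int_{J_n}\cD(u_n)^2dt\to0$. Then for every $\phi\in L^2$,
\[
\sup_{s,t\in J_n}\Big|\int(u_n(t)-u_n(s))\bar\phi\,r\,dr\Big|\to0.
\]
\end{lemma}
\begin{proof}
We may take $\phi$ smooth and supported in $[r_0,r_1]\subset(0,\infty)$. Let $R\ge r_1$, $q\in\cQ_0$ and $\delta=\|u_n(t)-q\|_{L^2(r<R)}$. On $[r_0,r_1]$,
\[
|A_\theta[u_n]-A_\theta[q]|\lesssim\delta,\qquad|A_t[u_n]-A_t[q]|\lesssim r_0^{-2}\delta+R^{-2},\qquad|q|\lesssim r_0^{-1}.
\]
Subtract from \eqref{1d} the static equation satisfied by $q$, and take the infimum over $q$. This gives
\[
\Big|\frac d{dt}\int u_n\bar\phi\,r\,dr\Big|\lesssim_\phi\big(1+\|r^{1/2}u_n(t)\|_{L^\infty(r\ge r_0)}\big)\big(R\,\cD(u_n(t))\big)^{1/2}+R^{-2}.
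\]
Integrate over $J_n$ using H\"older's inequality and Lemma \ref{lstr}. Then let $n\to\infty$, and afterwards $R\to\infty$.
\end{proof}

\begin{proposition}\label{pres}
Let $u$ be a solution on $[-1,0)$, and let $z$ be its weak limit at $t=0$. Then either $u(t)\to z$ in $L^2$, or $m\ge0$, $M[u]=M[Q]+M[z]$, and
\[
\|u(t)-z-Q_{\lambda(t),\gamma(t)}\|_{L^2}\to0,\qquad\lambda(t)=o(|t|^{1/2}),
\]
for some continuous $\lambda$ and $\gamma$.
\end{proposition}
\begin{proof}
By weak convergence, $\|u(t)-z\|^2_{L^2}\to M_*:=M[u]-M[z]$. Assume $M_*>0$. By Theorem \ref{tmor},
\begin{equation}\label{fin}
\int_{-1}^0\cD(u(t))^2dt<\infty.
\end{equation}

\noindent\emph{Step 1: a sequence of times.} By \eqref{fin} there are $t_n\to0$ with $|t_n|^{1/2}\cD(u(t_n))\to0$. Choose $N_n\to\infty$ so slowly that $R_n=N_n^2|t_n|^{1/2}$ satisfies $R_n\to0$ and $R_n\cD(u(t_n))\to0$. By the definition of $\cD$ and Proposition \ref{prad}, there are $q_n\in\cQ_0$ with
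\[
\|u(t_n)-z-q_n\|_{L^2(r<R_n)}\to0,\qquad\|u(t_n)-z\|_{L^2(r\ge R_n/N_n)}\to0.
\]
Thus $\|q_n\|^2_{L^2(r<R_n/N_n)}\to M_*>0$. So $m\ge0$, and for large $n$, $q_n$ is a soliton of scale $O(R_n/N_n)$. Its mass in $r\ge R_n$ tends to zero. Hence $u(t_n)-z-q_n\to0$ in $L^2$, and $M_*=M[Q]$.\medskip

\noindent\emph{Step 2: all times.} The function $h(t)=\operatorname{dist}_{L^2}(u(t)-z,\cQ)$ is continuous, and $h(t_n)\to0$. Suppose that $h(t)\not\to0$. Then there are $0<\delta<\frac12\|Q\|_{L^2}$ and $s_n\to0$ with $h(s_n)=\delta$. Choose $\lambda_n$, $\gamma_n$ with
\[
\|u(s_n)-z-Q_{\lambda_n,\gamma_n}\|_{L^2}\le2\delta.
\]
Proposition \ref{prad} gives $\|u(s_n)-z\|_{L^2(r\ge R)}\to0$ for each $R>0$, which forces $\lambda_n\to0$. Set
\begin{equation}\label{resc}
u_n(\tau,r)=e^{-i\gamma_n}\lambda_nu(s_n+\lambda_n^2\tau,\lambda_nr),\qquad z_n(r)=e^{-i\gamma_n}\lambda_nz(\lambda_nr).
\end{equation}
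Then $z_n\rightharpoonup0$. Along a subsequence $u_n(0)\rightharpoonup w$, where $\|w-Q\|_{L^2}\le2\delta$, so $w\ne0$.

By \eqref{fin}, $\int_{-1}^0\cD(u_n)^2d\tau\to0$. Pick $\tau_n\in[-1,0]$ with $\cD(u_n(\tau_n))\to0$. Lemma \ref{lstat} gives $u_n(\tau_n)\rightharpoonup w$, so $w\in\cQ$ by \eqref{weak}. Now $u_n(0)-z_n\rightharpoonup w$ and $\|u_n(0)-z_n\|_{L^2}^2\to M_*=M[w]$. The convergence is therefore strong, and $h(s_n)\to0$, a contradiction.

So $h(t)\to0$. For $t$ near zero, define $\lambda(t)$ by
\[
\int e^{-r/\lambda(t)}|u(t)-z|^2r\,dr=\int e^{-r}Q^2r\,dr.
\]
The left side is strictly increasing in $\lambda$. Hence $\lambda(t)$ is continuous, and is asymptotic to the scale of any soliton at distance $o(1)$ from $u(t)-z$. Let $\gamma(t)$ be a continuous argument of $\int(u(t)-z)Q_{\lambda(t),0}\,r\,dr$. Then $u(t)-z-Q_{\lambda(t),\gamma(t)}\to0$, and $\lambda(t)\to0$ as above.\medskip

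\noindent\emph{Step 3: the scale.} Suppose that $\lambda(s_n)\ge c|s_n|^{1/2}$ for some $c>0$ and $s_n\to0$. Use \eqref{resc} with $\lambda_n=\lambda(s_n)$ and $\gamma_n=\gamma(s_n)$. The intervals $J_n=[0,|s_n|/\lambda_n^2)$ have bounded length, and $u_n(\tau)\rightharpoonup z_n$ at the right endpoint. By \eqref{fin} and Lemma \ref{lstat}, $u_n(0)-z_n\rightharpoonup0$. But $u_n(0)-z_n\to Q$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tres}]
If $T_+<\infty$, translate and rescale so that $T_+=0$ and $-1\in I$. Since $u(t)$ has no strong limit, the second alternative of Proposition \ref{pres} holds, and we take $u_+=z$.

If $T_+=\infty$, apply Proposition \ref{pres} to $\tilde u=\mathcal Cu$ on $[-1,0)$, and let $z$ be its weak limit. We have
\[
u(t)=\mathcal U_t\,\tilde u(-1/t),\qquad\mathcal U_tg(r)=t^{-1}e^{ir^2/4t}g(r/t),
\]
and $\mathcal U_t$ is unitary. By the usual asymptotic formula for the free flow on $\R^2$, there is $u_+$ with $M[u_+]=M[z]$ and $\mathcal U_tz-e^{it\Delta_m}u_+\to0$ in $L^2$. So the first alternative means that $u$ scatters. In the second, let $\tilde\lambda$, $\tilde\gamma$ be the parameters of $\tilde u$, and put $\lambda(t)=t\tilde\lambda(-1/t)=o(\sqrt t)$ and $\gamma(t)=\tilde\gamma(-1/t)$. Then
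\[
u(t)-e^{it\Delta_m}u_+-e^{ir^2/4t}Q_{\lambda(t),\gamma(t)}\to0\quad\text{in }L^2.
\]
Since $\lambda(t)^2/t\to0$, dominated convergence removes the factor $e^{ir^2/4t}$.
\end{proof}

\section{The Liouville theorem}
So far we have used only that the right side of \eqref{mor} is bounded. Rigidity comes from the fact that it vanishes on solitons.

\begin{theorem}\label{tthr}
Let $m\ge0$, $u_0\in L^2$ and $M[u_0]=M[Q]$. If $u$ scatters in neither time direction, then $u_0\in\cQ$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{tres} in both directions. The radiation has mass zero at each end, so $d_\infty(u(t))\to0$ as $t\to T_\pm$. Letting $t_0\to T_-$ and $t_1\to T_+$ in \eqref{mor} gives $\cD(u(t))=0$ for almost every $t$. By \eqref{weak}, $u(t)\in\cQ$ at such a time. By uniqueness, $u$ is static.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tliou}]
Let $z$ be the weak limit of $\mathcal Cu$ at time zero. In either alternative of Proposition \ref{pres},
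\[
\lim_{t\to\infty}\|u(t)\|_{L^2(r\ge ct)}=\lim_{s\nearrow0}\|\mathcal Cu(s)\|_{L^2(r\ge c)}=\|z\|_{L^2(r\ge c)}\qquad\text{for every }c>0.
\]
So \eqref{cone} implies $z=0$. Since $u\ne0$, the second alternative must hold, which gives $m\ge0$ and $M[u]=M[Q]$. Also $u$ does not scatter forward, because a nonzero free wave violates \eqref{cone}. In case (i) the conclusion follows from Theorem \ref{tthr}. In case (ii) it follows from the theorem of Li and Liu recalled in Theorem \ref{tLL}.
\end{proof}

\begin{thebibliography}{KKO}
\bibitem[D1]{D1} B. Dodson, \emph{A Liouville theorem for the Chern--Simons--Schr\"odinger equation}, arXiv:2302.12384.
\bibitem[D2]{D2} B. Dodson, \emph{Sequential convergence of a solution to the Chern--Simons--Schr\"odinger equation}, arXiv:2309.10925.
\bibitem[D3]{D3} B. Dodson, \emph{Rigidity for the non self-dual Chern--Simons--Schr\"odinger equation at the level of the soliton}, arXiv:2408.00128.
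\bibitem[JP]{JP} R. Jackiw and S.-Y. Pi, \emph{Classical and quantal nonrelativistic Chern--Simons theory}, Phys. Rev. D 42 (1990).
\bibitem[KK]{KK} K. Kim and S. Kwon, \emph{On pseudoconformal blow-up solutions to the self-dual Chern--Simons--Schr\"odinger equation: existence, uniqueness, and instability}, arXiv:1909.01055.
\bibitem[KKO]{KKO} K. Kim, S. Kwon and S.-J. Oh, \emph{Soliton resolution for equivariant self-dual Chern--Simons--Schr\"odinger equation in weighted Sobolev class}, Amer. J. Math.; arXiv:2202.07314.
\bibitem[KTV]{KTV} R. Killip, T. Tao and M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. 11 (2009).
\bibitem[KwK]{KwK} B. Kwak and S. Kwon, \emph{A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation}, arXiv:2602.21968.
\bibitem[LL]{LL} Z. Li and B. Liu, \emph{On threshold solutions of equivariant Chern--Simons--Schr\"odinger equation}, arXiv:2010.09045.
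\bibitem[LS]{LS} B. Liu and P. Smith, \emph{Global wellposedness of the equivariant Chern--Simons--Schr\"odinger equation}, Rev. Mat. Iberoam. 32 (2016); arXiv:1312.5567.
\bibitem[LSo]{LSo} B. Liu and A. Soffer, \emph{A general scattering theory for nonlinear and non-autonomous Schr\"odinger type equations: a brief description}, arXiv:2012.14382.
\bibitem[MD]{MD} \emph{Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation}, preprint, arXiv:2612.14629.
\bibitem[So]{So} A. Soffer, \emph{A new paradigm for scattering theory of linear and nonlinear waves: review and open problem}, arXiv:2408.14269.
\bibitem[T1]{T1} T. Tao, \emph{Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Int. Math. Res. Not. (2001).
\bibitem[T2]{T2} T. Tao, \emph{Global existence and uniqueness results for weak solutions of the focusing mass-critical non-linear Schr\"odinger equation}, arXiv:0807.2676.
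\bibitem[TVZ]{TVZ} T. Tao, M. Visan and X. Zhang, \emph{Global well-posedness and scattering for the mass-critical nonlinear Schr\"odinger equation for radial data in high dimensions}, arXiv:math/0609692.
\end{thebibliography}
\end{document}
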